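# Noncommutative deformations detect the contractibility of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be a connected proper curve in a variety $X$ of any dimension, with any singularities, over an algebraically closed field of any characteristic. We prove that the noncommutative deformation algebra of $C$ is finite dimensional if and only if $C$ can be contracted to a point by a morphism $g$ that is an isomorphism elsewhere and satisfies $\mathbf Rg_*\mathcal O=\mathcal O$. For Calabi–Yau threefolds this proves the contraction conjecture of Brown–Wemyss and Kawamata, for any number of components. More generally, $C$ is formally a fibre of a morphism with $\mathbf Rf_*\mathcal O=\mathcal O$, possibly divisorial or of fibre type, if and only if its universal noncommutative deformation is a coherent sheaf. The support of that sheaf is then the exceptional locus.

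## 1. Introduction

Efimov, Lunts and Orlov [ELO] showed that, under finiteness hypotheses, the derived noncommutative deformations of an object are pro-represented by a DG algebra $\hat S$. For the structure sheaves of the components of a curve $C\subset X$, the multi-pointed version of $H^0(\hat S)$ is the *noncommutative deformation algebra* $\Lambda$ of $C$ (see [K], [HK] and §2). We ask what this formal moduli space knows about $X$.

On a smooth surface, the intersection matrix decides whether a curve can be contracted [G], [A1]. In higher dimensions even the normal bundle does not. The following replacement was proposed.

> **Contraction conjecture** ([BW1, Conjecture 1.5]). A connected union of smooth rational curves in a Calabi–Yau threefold contracts to a point in its formal neighbourhood, with an isomorphism elsewhere, if and only if $\dim\Lambda<\infty$.

Wemyss's October 2026 survey [W, §1.6] credits the conjecture also to Kawamata and treats it as open.

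### Previously known results

* Donovan and Wemyss [DW1] proved that flopping curves have $\dim\Lambda<\infty$. *Given* a birational contraction with fibres of dimension at most one and $\mathbf Rf_*\mathcal O=\mathcal O$, they showed that noncommutative deformations detect its non-isomorphism locus [DW2].
* For a single curve, the conjecture was known except when the normal bundle is $\mathcal O(1)\oplus\mathcal O(-3)$; see [R], [BW2] and [BW1, §1.5].
* Jiménez [J] gave a contractibility criterion of a different kind for smooth irreducible curves. Zerger [Z] treated chains of length-one curves in threefolds.
* Brown and Wemyss verified contractibility for explicit families of glued threefolds, as part of their classification of simple flops [BW3], [W].
* Bi [Bi] completed the proof that every finite dimensional one-vertex Jacobi algebra comes from *some* flop. This does not show that a given curve with that algebra contracts.

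### New results

Let $k$ be an algebraically closed field. A *curve neighbourhood* is a noetherian formal scheme $\mathfrak X$ over $k$ whose underlying reduced scheme is a connected proper curve $C=C_1\cup\dots\cup C_r$. The main example is the completion of a variety along a curve. We assume nothing about the singularities of $\mathfrak X$ or $C$.

A *rational contraction* of $C$ consists of:

* a complete noetherian local $k$-algebra $(R,\mathfrak m)$ with residue field $k$;
* a projective morphism $f\colon Y\to\operatorname{Spec}R$ with $\mathbf Rf_*\mathcal O_Y=\mathcal O$;
* an isomorphism of $\mathfrak X$ with the completion of $Y$ along the closed fibre.

Let $\operatorname{Ex}(f)$ be the union of the positive-dimensional fibres. Then $f$ is an isomorphism over the complement of $f(\operatorname{Ex}(f))$.

**Theorem A.** *For every curve neighbourhood, $\dim_k\Lambda<\infty$ if and only if $C$ has a rational contraction with $\operatorname{Ex}(f)=C$.*

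This follows from a criterion for arbitrary rational contractions. The universal noncommutative deformation is an inverse system of sheaves $(P_n)$, recalled in §2. We call it *coherent* if it is isomorphic, as a pro-object, to $(\mathcal P/\mathcal I^n\mathcal P)$ for a coherent sheaf $\mathcal P$ on $\mathfrak X$. Here $\mathcal I$ is the ideal of $C$. For a closed point $p\in C$ put
$$b_p=\sup_n\ \dim_k P_n\otimes k(p).$$

**Theorem B.** *For every curve neighbourhood the following are equivalent.*

* (a) *$C$ has a rational contraction $f\colon Y\to\operatorname{Spec}R$.*
* (b) *The universal noncommutative deformation is coherent.*
* (c) *$b_p<\infty$ for every closed point $p\in C$.*
* (d) *Every $C_i$ is isomorphic to $\mathbb P^1$, and $b_p<\infty$ for one closed point $p$.*

*Suppose they hold, and regard $\mathcal P$ as a coherent sheaf on $Y$. Then $\Lambda=\operatorname{End}_Y(\mathcal P)$ is a finite $R$-algebra, and*
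$$\operatorname{Supp}\mathcal P=\operatorname{Ex}(f),\qquad \operatorname{Supp}_R\Lambda=f(\operatorname{Ex}(f)).$$
*Moreover, every $b_p$ equals the sum of the multiplicities of the $C_i$ in the closed fibre.*

Now let $C$ be a connected proper reduced curve in a separated $k$-scheme $X$ of finite type. We say that $C$ *contracts to a point* if there is a proper morphism $g\colon X\to X'$ to an algebraic space of finite type which sends $C$ to a closed point $x$ and induces $X\setminus C\cong X'\setminus\{x\}$.

**Theorem C.**

1. *$\dim_k\Lambda<\infty$ if and only if $C$ contracts to a point by a morphism with $\mathbf Rg_*\mathcal O_X=\mathcal O_{X'}$.*
2. *Suppose that $\operatorname{char}k=0$, that $X$ is a smooth or klt variety of dimension at least $2$, and that $K_X\cdot C_i\le0$ for all $i$. Then $C$ contracts to a point if and only if $\dim_k\Lambda<\infty$. In particular, the contraction conjecture is true.*
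3. *A connected compact curve with $\dim_{\mathbb C}\Lambda<\infty$ in a reduced complex space can be contracted to a point analytically.*

Thus the "nc rigid" curves of Hua and Keller [HK] in complex Calabi–Yau threefolds are exactly the flopping curves. So $\Lambda$ determines the completed singularity to which such a curve contracts [JKM]. If the curve is irreducible, its formal neighbourhood appears in the list of [BW3].

The condition on $K_X$ in (2) cannot be dropped. A negative definite cycle of smooth rational curves on a surface contracts to a cusp, which is not a rational singularity, so $\dim\Lambda=\infty$ by (1).

### Method

The difficulty is to find the scheme-theoretic fibre before any contraction is known to exist. We extend the skyscraper sheaf of a point by the sheaves $\mathcal O_{C_i}(-1)$ for as long as possible. The finiteness hypothesis makes this process stop. Every sheaf obtained is stable with Euler characteristic one, and this forces the last one to be the structure sheaf of a subscheme with semipositive ideal (§3). That subscheme is the fibre. No classification is used.

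Passing from a semipositive ideal to a contraction (§4) follows the classical pattern of [A1], [R] and [J]. The bundle used in §5 is Van den Bergh's [V]. For a given contraction, the description in §5 is close to [DW2] and [BB].

## 2. Preliminaries

Fix a curve neighbourhood $\mathfrak X$. The thickenings $W_m=V(\mathcal I^m)$ are one-dimensional projective $k$-schemes. Let $\mathcal T\subset\operatorname{coh}\mathfrak X$ be the Serre subcategory of sheaves killed by a power of $\mathcal I$. We write $\operatorname{Ext}^1$ for the Yoneda group in $\operatorname{coh}\mathfrak X$.

On $\mathcal T$ the groups $H^0$, $H^1$, $\operatorname{Hom}$ and $\operatorname{Ext}^1$ are finite dimensional. Also $H^2=0$, so $H^1$ is right exact. For $F\in\mathcal T$, let $\mu(F)$ be the sum of the lengths of $F$ at the generic points of $C$.

Since $H^2$ vanishes, line bundles lift from $W_m$ to $W_{m+1}$. So we may choose a line bundle $L$ on $\mathfrak X$ of degree one on every $C_i$. Put
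$$S_i=L^{-1}|_{C_i}.$$
Twisting by $L$ is an autoequivalence, so the collections $\{S_i\}$ and $\{\mathcal O_{C_i}\}$ have the same deformation theory. We use the former.

### The deformation algebra

Let $\mathcal A\subset\mathcal T$ be the category of iterated extensions of the $S_i$. We have $\operatorname{End}(S_i)=k$, and $\operatorname{Hom}(S_i,S_j)=0$ for $i\ne j$. It is a standard consequence that $\mathcal A$ is closed under kernels and cokernels, and that its simple objects are the $S_i$. The length of $F\in\mathcal A$ is $\mu(F)$.

Put $P_1=\bigoplus S_i$, and define $P_{n+1}$ as the universal extension
$$0\to\bigoplus_i\operatorname{Ext}^1(P_n,S_i)^*\otimes S_i\to P_{n+1}\to P_n\to0 .$$
Kawamata [K] proves that $(P_n)$ is the versal $r$-pointed noncommutative deformation of $\{S_i\}$. Its parameter algebra is
$$\Lambda=\varprojlim\operatorname{End}(P_n).$$
The transition maps are surjective, $\dim_k\operatorname{End}(P_n)=\mu(P_n)$, and $\Lambda$ is the endomorphism algebra of the pro-object $(P_n)$. In particular, $\dim_k\Lambda<\infty$ if and only if $(P_n)$ is eventually constant.

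**Lemma 2.1.** *The functor $h(F)=\varinjlim\operatorname{Hom}(P_n,F)$ is exact on $\mathcal A$. For $F\in\mathcal A$ and $n\gg0$ we have $\dim\operatorname{Hom}(P_n,F)=\mu(F)$.*

*Proof.* By universality, $\operatorname{Hom}(P_n,S_i)\to\operatorname{Hom}(P_{n+1},S_i)$ is bijective and $\operatorname{Ext}^1(P_n,S_i)\to\operatorname{Ext}^1(P_{n+1},S_i)$ is zero. So $h(S_i)=k$, and $\varinjlim\operatorname{Ext}^1(P_n,F)=0$ for all $F\in\mathcal A$, by induction on length. Hence $h$ is exact and $\dim h(F)=\mu(F)$. The transition maps defining $h$ are injective, which gives the last claim. ∎

**Lemma 2.2.** *If $b_p<\infty$ for some $p\in C_i$, then $C_i\cong\mathbb P^1$.*

*Proof.* Otherwise $H^1(\mathcal O_{C_i})\neq0$. Starting with $U_1=S_i$, choose nonsplit extensions of vector bundles on $C_i$
$$0\to S_i\to U_{n+1}\to U_n\to0 .$$
They exist because $S_i$ is a subbundle of $U_n$, so that $H^1(\mathcal Hom(U_n,S_i))$ surjects onto $H^1(\mathcal O_{C_i})$.

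As the extensions are nonsplit, every map from $U_n$ to any $S_j$ factors through $U_1$. By Lemma 2.1, the projection $P_m\to U_1$ lifts to $P_m\to U_n$ for $m\gg0$. The cokernel of this lift lies in $\mathcal A$ and has no simple quotient, so it is zero. Thus $b_p\ge n$ for all $n$, a contradiction. ∎

**In the rest of §2, in §3, and in §4 up to Proposition 4.2, we assume that every $C_i$ is isomorphic to $\mathbb P^1$.** Thus $S_i=\mathcal O_{C_i}(-1)$.

Call a sheaf *acyclic* if all its cohomology vanishes, including $H^0$. Objects of $\mathcal A$ are acyclic.

**Lemma 2.3.** *The acyclic objects of $\mathcal T$ are closed under images, kernels and cokernels. An acyclic quotient of an object of $\mathcal A$ lies in $\mathcal A$.*

*Proof.* The image of a map between acyclic sheaves has $H^0=0$ because it is a subsheaf of the target. It has $H^1=0$ because it is a quotient of the source. The long exact sequences then show that the kernel and cokernel are acyclic.

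A nonzero acyclic sheaf has $\mu>0$. So the acyclic sheaves form an abelian category of finite length, in which each $S_i$ is simple. The subcategory $\mathcal A$ consists of the objects whose composition factors are all among the $S_i$. The second claim follows from the Jordan–Hölder theorem. ∎

**Lemma 2.4.** *There is an exact duality $F\mapsto F^\vee$ on $\mathcal A$, preserving $\mu$, such that for every closed point $p$*
$$\operatorname{Ext}^1(k(p),F^\vee)\cong\operatorname{Hom}(F,k(p)).$$

*Proof.* Let $\mathbb D$ be Grothendieck duality on $D^b(\operatorname{coh}W_m)$, relative to $k$. It commutes with pushforward along closed immersions. Hence $\mathbb Dk(p)=k(p)$ and
$$\mathbb DS_i=\mathcal Hom(S_i,\omega_{C_i})[1]\cong S_i[1].$$
So $F^\vee=(\mathbb DF)[-1]$ defines an exact duality on $\mathcal A$, independent of the choice of $m\gg 0$. For $m$ large, every extension of $k(p)$ by $F^\vee$ lives on $W_m$. Therefore
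$$\operatorname{Ext}^1(k(p),F^\vee)=\operatorname{Hom}(\mathbb Dk(p),\mathbb DF)=\operatorname{Hom}(F,k(p)).\qquad∎$$

## 3. Constructing the fibre

Call a coherent sheaf $G$ on $\mathfrak X$ *nef* if $\operatorname{Hom}(G,S_i)=0$ for all $i$. A coherent sheaf on $\mathbb P^1$ is a direct sum of line bundles and a torsion sheaf. So $G$ is nef if and only if every restriction $G|_{C_i}=G\otimes\mathcal O_{C_i}$ is globally generated. Quotients and tensor products of nef sheaves are therefore nef. A nef sheaf has no nonzero map to an object of $\mathcal A$.

Fix a closed point $p\in C$. A *$p$-extension* is a nef sheaf $E$ together with an exact sequence
$$0\to A\to E\to k(p)\to0,\qquad A\in\mathcal A. \tag{1}$$
For example, $k(p)$ is a $p$-extension. Since $A$ is acyclic, the map $H^0(E)\to H^0(k(p))=k$ is bijective and $H^1(E)=0$. We write $s$ for a nonzero section of $E$.

**Lemma 3.1.** *Every $p$-extension satisfies $\mu(E)\le b_p$.*

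*Proof.* For $B\in\mathcal A$ we have $\operatorname{Hom}(E,B)=0$. So (1) gives an injection $\operatorname{Hom}(A,B)\hookrightarrow\operatorname{Ext}^1(k(p),B)$. Take $B=P_n^\vee$. By Lemma 2.4 this becomes
$$\operatorname{Hom}(P_n,A^\vee)\hookrightarrow\operatorname{Hom}(P_n,k(p)).$$
For $n\gg0$ the left side has dimension $\mu(A)=\mu(E)$, by Lemma 2.1. The right side has dimension at most $b_p$. ∎

**Lemma 3.2 (stability).** *Let $E$ be a $p$-extension. Every subsheaf $G\subsetneq E$ has $\chi(G)\le0$. Consequently $\operatorname{End}(E)=k$.*

*Proof.* Suppose $G\subset E$ has $\chi(G)\ge1$. Since $h^0(E)=1$, we get $H^0(G)=H^0(E)$ and $H^1(G)=0$. Hence $E/G$ is acyclic.

Since $G$ contains $s$, it surjects onto $k(p)$. So $E/G$ is a quotient of $A$, and $E/G\in\mathcal A$ by Lemma 2.3. As $E$ is nef, $E/G=0$. This proves the first claim.

Suppose an endomorphism $\varphi\ne0$ of $E$ is not injective. Then it is not surjective either, since $E$ is noetherian. So its kernel and image are both proper subsheaves, and
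$$1=\chi(E)=\chi(\ker\varphi)+\chi(\operatorname{im}\varphi)\le0,$$
which is absurd. Thus $\operatorname{End}(E)$ is a finite dimensional $k$-algebra without zero divisors, so it equals $k$. ∎

**Proposition 3.3.** *Suppose that $\mu$ is bounded on the $p$-extensions. Then there is a closed subscheme $Z\subset\mathfrak X$, with $\mathcal O_Z\in\mathcal T$ and $Z_{\rm red}=C$, such that:*

* (i) *the ideal $\mathcal J$ of $Z$ is nef;*
* (ii) *for every closed point $q\in C$, the ideal $M_q=\ker(\mathcal O_Z\to k(q))$ lies in $\mathcal A$;*
* (iii) *$b_q=\mu(\mathcal O_Z)$ for every closed point $q\in C$.*

*Proof.* Choose a $p$-extension $E$ with $\mu(E)$ maximal.

*Step 1: $\operatorname{Ext}^1(E,B)=0$ for all $B\in\mathcal A$.* It is enough to take $B=S_i$. Suppose that
$$0\to S_i\to E'\to E\to0$$
is nonsplit. A map $E'\to S_j$ that is nonzero on $S_i$ would have $j=i$ and would split the sequence. So every map $E'\to S_j$ factors through $E$, and is therefore zero. Thus $E'$ is nef. The kernel of $E'\to k(p)$ is an extension of $A$ by $S_i$. So $E'$ is a $p$-extension with larger $\mu$, a contradiction.

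*Step 2: $\dim E\otimes k(p)=1$.* Apply $\operatorname{Hom}(E,-)$ to (1). Both $\operatorname{Hom}(E,A)$ and $\operatorname{Ext}^1(E,A)$ vanish. By Lemma 3.2,
$$\operatorname{Hom}(E,k(p))\cong\operatorname{End}(E)=k .$$

*Step 3: every $E|_{C_i}$ is a trivial vector bundle.* Pullback along $E\to E|_{C_i}$ gives a map
$$\operatorname{Ext}^1_{C_i}(E|_{C_i},S_i)\to\operatorname{Ext}^1(E,S_i).$$
It is injective, because any map from $E$ to an $\mathcal O_{C_i}$-module factors through $E|_{C_i}$. So on $C_i=\mathbb P^1$,
$$\operatorname{Hom}(E|_{C_i},\mathcal O(-1))=\operatorname{Ext}^1_{C_i}(E|_{C_i},\mathcal O(-1))=0 .$$
The first vanishing excludes summands of negative degree. The second excludes torsion and summands of positive degree.

*Step 4: $s$ generates $E$.* By Step 3, $\dim E\otimes k(q)$ is constant as $q$ moves along any $C_i$. By Step 2 and the connectedness of $C$, it is always $1$. So $E|_{C_i}\cong\mathcal O_{C_i}$ for all $i$.

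Hence $s|_{C_i}$ vanishes either everywhere or nowhere. It does not vanish at $p$, so by connectedness it vanishes nowhere on $C$. By Nakayama's lemma, $s\colon\mathcal O_{\mathfrak X}\to E$ is surjective. Thus $E=\mathcal O_Z$ with $Z_{\rm red}=C$.

*Step 5: the three properties.* The exact sequence
$$0=H^0(S_i)\to\operatorname{Hom}(\mathcal J,S_i)\to\operatorname{Ext}^1(\mathcal O_Z,S_i)=0$$
proves (i).

For (ii), let $I_i=\ker(\mathcal O_Z\to\mathcal O_{C_i})$. For each $q\in C_i$ there is an exact sequence
$$0\to I_i\to M_q\to\mathcal O_{C_i}(-q)\cong S_i\to0 .$$
So $M_q\in\mathcal A$ if and only if $I_i\in\mathcal A$. Since $M_p=A$ lies in $\mathcal A$ and $C$ is connected, (ii) follows.

Finally, nefness and Step 1 give $\operatorname{Hom}(M_q,B)\cong\operatorname{Ext}^1(k(q),B)$ for $B\in\mathcal A$. Taking $B=P_n^\vee$ gives $\operatorname{Hom}(P_n,M_q^\vee)\cong\operatorname{Hom}(P_n,k(q))$. Now (iii) follows from Lemma 2.1. ∎

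## 4. Constructing the contraction

**Lemma 4.1.** *Let $Z$ and $\mathcal J$ be as in Proposition 3.3, and let $G$ be a nef coherent sheaf on $\mathfrak X$. Then $G$ is generated by finitely many global sections, and $H^1(G/\mathcal J^nG)=0$ for all $n$.*

*Proof.* We have $H^1(G\otimes S_i)=0$ because $G|_{C_i}$ is globally generated. The functor $H^1(G\otimes-)$ is right exact on $\mathcal T$, so it vanishes on $\mathcal A$.

Suppose first that $\mathcal JG=0$. For every closed point $q$, the sheaf $M_qG$ is a quotient of $G\otimes M_q$. So $H^1(M_qG)=0$ by (ii). The sequence
$$0\to M_qG\to G\to G\otimes k(q)\to0$$
shows that $H^1(G)=0$ and that $G$ is generated by global sections at $q$.

In general, $\mathcal J^nG/\mathcal J^{n+1}G$ is a quotient of $\mathcal J^{\otimes n}\otimes G$, so it is nef by (i). It is killed by $\mathcal J$, so its $H^1$ vanishes. Hence $H^1(G/\mathcal J^nG)=0$ for all $n$, and the maps
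$$H^0(G/\mathcal J^{n+1}G)\to H^0(G/\mathcal J^nG)$$
are surjective. Since $\mathcal J$ is an ideal of definition, $H^0(G)=\varprojlim H^0(G/\mathcal J^nG)$. So a basis of $H^0(G/\mathcal JG)$ lifts to $H^0(G)$, and the lifts generate $G$ by Nakayama's lemma. ∎

We use the following results from [EGA, 4.1.5, 5.1.4, 5.4.5]. Let $Y$ be a proper scheme over a complete noetherian local ring. Completion along the closed fibre is an equivalence on coherent sheaves, and cohomology on $Y$ is the inverse limit of cohomology on the thickened fibres. Further, let a proper adic formal scheme over such a ring carry a line bundle that is ample on the closed fibre. Then it is the completion of a projective scheme, and the bundle comes from an ample one.

**Proposition 4.2.** *If $\mu$ is bounded on the $p$-extensions, then $C$ has a rational contraction.*

*Proof.* By Lemma 4.1 applied to $G=\mathcal J$, there are global sections $t_1,\dots,t_e$ generating $\mathcal J$. They define an adic morphism
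$$\mathfrak X\to\operatorname{Spf}k[[t_1,\dots,t_e]]$$
with closed fibre $Z$. It is proper, and $L|_Z$ is ample. So $\mathfrak X$ is the completion of a projective $k[[t_1,\dots,t_e]]$-scheme $Y$.

For $j>0$, Lemma 4.1 applied to $G=\mathcal O_{\mathfrak X}$ gives
$$H^j(\mathcal O_Y)=\varprojlim H^j(\mathcal O_{\mathfrak X}/\mathcal J^n)=0 .$$
The ring $R=H^0(\mathcal O_Y)$ is finite over $k[[t_1,\dots,t_e]]$, so it is a product of complete noetherian local rings with residue field $k$. There is only one factor, because $C$ is connected. Then $Y\to\operatorname{Spec}R$ is a rational contraction. ∎

**Proposition 4.3.** *Conversely, suppose that a curve neighbourhood has a rational contraction $f\colon Y\to\operatorname{Spec}R$. Then every $C_i$ is isomorphic to $\mathbb P^1$, and $\mu$ is bounded on the $p$-extensions for every $p$. The subscheme $Z$ constructed in Proposition 3.3 is the closed fibre of $f$.*

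*Proof.* By semicontinuity, all fibres of $f$ have dimension at most one. So $H^2$ vanishes on coherent sheaves on $Y$, and hence $H^1(\mathcal O_W)=0$ for every closed subscheme $W\subset Y$. In particular $C_i\cong\mathbb P^1$.

Let $E$ be a $p$-extension. The subsheaf generated by $s$ has the form $\mathcal O_W$, and $\chi(\mathcal O_W)=h^0(\mathcal O_W)\ge1$. By Lemma 3.2, $E=\mathcal O_W$. The ring $R$ acts on $E$ through $\operatorname{End}(E)=k$, so $\mathfrak mE=0$. Thus $E$ is a quotient of $\mathcal O_Y/\mathfrak m\mathcal O_Y$, which bounds $\mu(E)$.

Taking $E=\mathcal O_Z$ gives $\mathfrak m\mathcal O_{\mathfrak X}\subset\mathcal J$. By Lemma 4.1, $\mathcal J$ is generated by global sections. These are non-units of $H^0(\mathcal O_{\mathfrak X})=R$, so $\mathcal J=\mathfrak m\mathcal O_{\mathfrak X}$. ∎

## 5. The universal deformation and the exceptional locus

Let $f\colon Y\to\operatorname{Spec}R$ be a rational contraction. By Proposition 4.3, all the preceding results apply. We regard $L$ as an ample line bundle on $Y$, and $\mathcal T$ as the category of coherent sheaves on $Y$ supported on $C$.

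**Lemma 5.1.** *Every acyclic $F\in\mathcal T$ lies in $\mathcal A$.*

*Proof.* If $F\neq0$, then $F$ is not globally generated, so it is not nef by Lemma 4.1. Choose a nonzero map $F\to S_i$. By Lemma 2.3 its image is acyclic, hence equal to $S_i$, and its kernel is acyclic. Induct on $\mu(F)$. ∎

A finite set of generators of the $R$-module $H^1(Y,L^{-1})$ defines an extension
$$0\to L^{-1}\to N\to\mathcal O_Y^{\oplus a}\to0 \tag{2}$$
with $H^1(N)=0$. Let $N'\subset N$ be the subsheaf generated by all global sections, and put
$$Q=N/N'.$$
We have $H^0(N')=H^0(N)$. Also $H^1(N')=0$, since $N'$ is a quotient of a trivial bundle. So $Q$ is acyclic.

**Proposition 5.2.** *The pro-objects $(P_n)$ and $(Q/\mathfrak m^nQ)$ are isomorphic.*

*Proof.* The sheaf $Q/\mathfrak m^nQ$ is the cokernel of a map $Q^{\oplus c}\to Q$. Since $H^2$ vanishes on $Y$, the argument of Lemma 2.3 shows that it is acyclic. By Lemma 5.1 it lies in $\mathcal A$. Hence $(Q/\mathfrak m^nQ)$ is a pro-object of $\mathcal A$, and it pro-represents the functor $h'=\operatorname{Hom}(Q,-)$ on $\mathcal A$.

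Every $F\in\mathcal A$ is acyclic, so the definition of $Q$ and the sequence (2) give
$$h'(F)=\operatorname{Hom}(N,F)=\operatorname{Hom}(L^{-1},F)=H^0(F\otimes L).$$
The sheaf $F\otimes L$ is an iterated extension of the $\mathcal O_{C_i}$, so its $H^1$ vanishes. Thus $h'$ is exact, and $h'(S_i)=k$.

Choose a map $Q\to P_1=\bigoplus S_i$ with all components nonzero. By exactness of $h'$, it lifts to a compatible system of maps $Q\to P_n$. These define a natural transformation $h\to h'$ of exact functors, which is bijective on every $S_i$. It is therefore an isomorphism, and the claim follows from Yoneda's lemma. ∎

**Proposition 5.3.** $\operatorname{Supp}Q=\operatorname{Ex}(f)$.

*Proof.* Let $y\in\operatorname{Spec}R$. Suppose $f^{-1}(y)$ is finite. Then $f$ is finite over a neighbourhood of $y$, hence an isomorphism there, because $f_*\mathcal O_Y=\mathcal O$. Since $f_*Q=0$, the sheaf $Q$ vanishes along $f^{-1}(y)$.

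Otherwise $f^{-1}(y)$ is one-dimensional. It is connected by Zariski's connectedness theorem, so any point $z$ in it lies on an integral curve $\Gamma\subset f^{-1}(y)$, proper over $k(y)$. If $Q_z=0$, then $N$ is generated at $z$ by global sections. So $\det N=L^{-1}$ has a section that does not vanish at $z$. This is impossible, because $L$ has positive degree on $\Gamma$. ∎

### Proof of Theorem B

If (b) holds, then every $P_n$ is a quotient of $\mathcal P$, which gives (c). Lemma 2.2 gives (c) ⇒ (d). Lemma 3.1 and Proposition 4.2 give (d) ⇒ (a). Proposition 5.2 gives (a) ⇒ (b) with $\mathcal P=Q$, since $\mathcal I$ and $\mathfrak m\mathcal O_{\mathfrak X}$ define the same topology.

Suppose these conditions hold. The endomorphism algebra of the pro-object $(Q/\mathfrak m^nQ)$ is that of the completion of $Q$, which is $\operatorname{End}_Y(Q)$. So $\Lambda=\operatorname{End}_Y(Q)$, and this is finite over $R$.

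The localisation $\Lambda_y$ is zero exactly when $Q$ vanishes on $Y\times_R\operatorname{Spec}R_y$. Since $f$ is closed, this means $y\notin f(\operatorname{Supp}Q)$. Both support formulas now follow from Proposition 5.3. The formula for $b_p$ follows from Propositions 3.3(iii) and 4.3. ∎

### Proof of Theorem A

If $\dim_k\Lambda<\infty$, then $(P_n)$ is eventually constant, so condition (c) holds and a rational contraction exists. For any rational contraction, $\Lambda$ is a finite $R$-module with support $f(\operatorname{Ex}(f))$. So $\Lambda$ is finite dimensional if and only if $f(\operatorname{Ex}(f))=\{\mathfrak m\}$, that is, if and only if $\operatorname{Ex}(f)=C$. ∎

## 6. Proof of Theorem C

We use Artin's contraction theorem [A2, Theorem 3.1], [St, Tag 0GIB] in the following form. Suppose that the completion of $X$ along $C$ is also the completion, along the closed fibre, of a proper scheme $Y$ over a complete noetherian local $k$-algebra $R$ with residue field $k$. Suppose that $Y\to\operatorname{Spec}R$ is an isomorphism over the punctured spectrum. Then $\mathfrak X\to\operatorname{Spf}R$ is a formal modification, and it is the completion of a morphism $g\colon X\to X'$ contracting $C$ to a point.

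**(1)** If $\dim_k\Lambda<\infty$, Theorem A and Artin's theorem give a contraction $g$. By the theorem on formal functions, the completed stalk of $R^jg_*\mathcal O_X$ at $x$ is $H^j(\mathcal O_Y)$. Hence $\mathbf Rg_*\mathcal O_X=\mathcal O_{X'}$.

Conversely, given such a $g$, let $R$ be the completed local ring of $X'$ at $x$. Then $Y=X\times_{X'}\operatorname{Spec}R$ is a proper $R$-scheme with completion $\mathfrak X$. It is projective because $L$ algebraizes to an ample bundle. By flat base change it is a rational contraction with exceptional locus $C$. Theorem A gives $\dim_k\Lambda<\infty$.

**(2)** By (1), it remains to show that if $C$ contracts to a point, then it does so with $\mathbf Rg_*\mathcal O_X=\mathcal O_{X'}$. By Stein factorisation we may assume $g_*\mathcal O_X=\mathcal O_{X'}$. The divisor $-K_X$ is $g$-nef by hypothesis, and $g$-big because $g$ is birational. For klt $X$, the relative Kawamata–Viehweg theorem [KMM, Theorem 1-2-5 and Remark 1-2-6] then gives $R^jg_*\mathcal O_X=0$ for $j>0$. We apply it étale locally on $X'$.

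By Artin's theorem, a contraction of the formal neighbourhood gives a contraction of $X$. So the formal statement of the conjecture follows as well.

**(3)** The thickenings of a compact analytic curve are projective. By GAGA they define a curve neighbourhood with the same category $\mathcal T$, and hence the same $\Lambda$. Let $f\colon Y\to\operatorname{Spec}R$ be given by Theorem A. Let $\mathcal K\subset\mathcal O_Y$ be the image of the evaluation map
$$H^0(Y,L^{-1})\otimes_RL\to\mathcal O_Y .$$
Every section of $L^{-1}$ vanishes on $C$. The sections generate $L^{-1}$ away from $C$, because $f$ is an isomorphism over the punctured spectrum. So the zero set of $\mathcal K$ is exactly $C$.

In particular $\mathcal K$ contains a power of $\mathcal I$, so it corresponds to a coherent analytic ideal. By construction, $\mathcal K/\mathcal K^2$ is a quotient of a finite sum of copies of the ample bundle $L$. Its associated linear space, the normal space of $\mathcal K$, is thus a closed linear subspace of a negative vector bundle, so it is weakly negative.

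Grauert's criterion [G, §3, Satz 8] states that a compact nowhere discrete analytic set is exceptional if it is the zero set of a coherent ideal with weakly negative normal space. Hence $C$ contracts analytically to a point. ∎
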